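# Optimal low-treewidth additive embeddings of minor-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cohen-Addad, Filtser, Klein and Le embedded every $K_r$-minor-free graph of diameter $D$ into a random graph of treewidth $O_r(\varepsilon^{-2}\log n)$ with expected additive distortion $\varepsilon D$. They asked whether the treewidth can be made independent of $n$. We show that treewidth $O_r(\varepsilon^{-1}\log(1/\varepsilon))$ suffices, and that this is optimal for every $r\ge 6$. A rooted form of the embedding gives an efficient approximation scheme for bounded-capacity vehicle routing whose dependence on $1/\varepsilon$ is singly exponential.

## 1. Introduction

Let $G$ be a connected $n$-vertex graph with positive edge lengths and diameter $D$. An *embedding* of $G$ is a graph $H$ with nonnegative edge lengths such that $V(G)\subseteq V(H)$ and $d_H\ge d_G$ on $V(G)$. A random embedding has *additive distortion* $\varepsilon D$ if $\mathbb E\,d_H(u,v)\le d_G(u,v)+\varepsilon D$ for all $u,v\in V(G)$.

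### Previous results

The following treewidth bounds were known for additive distortion $\varepsilon D$.

| Graph class | Treewidth | Source |
|---|---|---|
| $K_r$-minor-free | $O_r(\varepsilon^{-2}\log n)$ | [CFKL, Theorem 2] |
| $K_r$-minor-free | $O_r(\varepsilon^{-2}(\log\log n)^2)$ | Filtser and Le [FL] |
| $K_r$-minor-free | $O_r(\varepsilon^{-1}\log n)$ | Le [Le], 2026 |
| apex-minor-free, deterministic | $2^{O(1/\varepsilon)}$ | Chang et al. [CCL24] |
| planar, deterministic | $O(\varepsilon^{-4})$ | Chang et al. [CCL23], after [FKS] |
| planar, deterministic | $O(\varepsilon^{-1}(\log\log n)^2)$ | [FL] |

Le's embedding, which follows [CLPP, CCC], even has expected multiplicative distortion $1+\varepsilon$. Deterministic embeddings need treewidth $\Omega(1/\varepsilon)$ for planar graphs [FL] and $\Omega(\sqrt n)$ for $K_6$-minor-free graphs [CFKL]. The first open problem of [CFKL] asks for a random embedding of minor-free graphs with treewidth independent of $n$. To our knowledge it has remained open.

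### New results

**Theorem 1.** Fix integers $r\ge4$ and $c\ge1$. Given a $K_r$-minor-free graph $G$, a vertex $o$ and $\varepsilon\in(0,1/2]$, one can sample, in expected time polynomial in the input size and $1/\varepsilon$, an embedding $H$ of treewidth $O_{r,c}(\varepsilon^{-1}\log(1/\varepsilon))$ such that for all $u,v\in V(G)$,
$$\mathbb E\,d_H(u,v)\le(1+\varepsilon)\,d_G(u,v)+\varepsilon^c\big(d_G(o,u)+d_G(o,v)\big).$$
In particular, additive distortion $\varepsilon D$ is achievable with treewidth $O_r(\varepsilon^{-1}\log(1/\varepsilon))$.

**Theorem 2.** For every sufficiently small $\varepsilon>0$ there is a $K_6$-minor-free graph for which every random embedding with additive distortion $\varepsilon D$ uses a host of treewidth $\Omega(\varepsilon^{-1}\log(1/\varepsilon))$.

So the optimal treewidth in the embedding theorem of [CFKL] is $\Theta_r(\varepsilon^{-1}\log(1/\varepsilon))$ for every $r\ge6$. We do not claim optimality for planar graphs, and we do not address the subset-spanner theorem of [CFKL].

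**Corollary 3.** For fixed $r$ and fixed vehicle capacity, capacitated vehicle routing in $K_r$-minor-free graphs has a randomized $(1+\varepsilon)$-approximation whose running time is $2^{O(\varepsilon^{-2}\log^2(1/\varepsilon))}$ times a polynomial in the input size.

Filtser and Le [FL] note that earlier schemes are doubly exponential in $1/\varepsilon$, even for planar graphs, and pose singly exponential dependence as an open problem.

### Outline and credit

We fix weights on the vertex pairs and minimize the weighted error, as in [Le]. We cut the graph recursively along a hierarchy of clusters, as in [CLPP, CCC], and reroute cut edges through portals. Two ideas give the optimal bound.

1. If the cut is a level set of a function to the line, then clusters of all scales can share few portals (Lemma 8).
2. A potential function charges the cost of the whole recursion to the scales of the hierarchy, regardless of the recursion depth (Proposition 9).

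Finally we shortcut the recursion tree, an idea from [FL]. This lets us stop at a resolution polynomial in $\varepsilon$, so only $O(\log(1/\varepsilon))$ scales occur.

## 2. Preliminaries

In Sections 2–6, hidden constants depend only on $r$ and $c$. Sometimes we need a constant number of computable nonnegative random quantities to be within a constant factor of given bounds on their expectations. We then resample until they are, which takes $O(1)$ expected trials by Markov's inequality.

We use two known partition theorems. There are constants $\beta\ge1$ and $h\ge3$, depending on $r$, such that the following partitions of a connected $K_r$-minor-free graph $F$ can be sampled in polynomial time.

**(T1)** [KPR, FT] For positive edge lengths and $\Delta>0$: a partition into sets of $d_F$-diameter at most $\Delta$, such that each ball of radius $a$ is split with probability at most $\beta a/\Delta$.

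**(T2)** [CCC, Theorem 2.3 and Section 6] For unit edge lengths and a power of two $R\ge2$: a partition into sets inducing connected subgraphs of diameter at most $R$, such that each edge is cut with probability at most $\beta/R$. If $F$ has diameter at most $2R$, one can also ensure that any two sets are joined, in the quotient graph, by a path with at most $h$ vertices.

Statement (T2) is the stochastic shortcut partition from which each level of the clustering chains of [CCC] is built.

An *elimination forest* of a graph is a rooted forest on its vertices in which the two ends of every edge are comparable. Every connected vertex set then contains a *top vertex*, which is an ancestor of all the others.

The next lemma is a form of fractional treedepth-fragility [DS, HLMR]. We give a short algorithmic proof using the cop decomposition [And, AGGNT].

**Lemma 4.** Given a $K_r$-minor-free graph $Q$ and an integer $a\ge2$, one can sample a vertex set $Y$, containing each vertex with probability at most $r/a$, together with an elimination forest of $Q-Y$ that has at most $ra^{2r}$ levels.

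*Proof.* **Partitioning.** Build connected parts one at a time. Take a component $C$ of the unassigned vertices. Inductively, the parts adjacent to $C$ are pairwise adjacent, so there are at most $t=r-2$ of them. Choose $x\in C$. The new part $X$ consists of $x$ and, for each adjacent part, a shortest path in $Q[C]$ from $x$ to a neighbor of that part. This preserves the inductive property. Put $g_X(v)=d_{Q[C]}(x,v)$ for $v\in C$, using unit lengths. Then:

- $X$ has at most $r$ vertices with any one value of $g_X$;
- $g_X$ is defined on every connected set whose earliest part is $X$;
- in the quotient graph, the earlier neighbors of each part form a clique of size at most $t$.

**Deleting parts.** Call a path *decreasing* if every step goes to an earlier vertex. We claim that in any ordered graph with the third property, one can delete each vertex with probability at most $t/a$ so that every surviving decreasing path has at most $a^t$ vertices.

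This is trivial for $t=0$. Otherwise, put a vertex in layer $0$ if it has no earlier neighbor, and in the layer after that of its earliest neighbor if it has one. By induction along the order and the clique property, every earlier neighbor of a vertex is in the same layer or the preceding one. Each layer has the third property with $t-1$ in place of $t$. Delete the layers in a random residue class modulo $a$, and apply induction inside each layer. A surviving decreasing path visits fewer than $a$ layers, each in one contiguous stretch. This proves the claim. Apply it to the quotient graph and delete the chosen parts.

**Building the forest.** For each remaining component $K$, let $X$ be the earliest part meeting $K$. Delete the vertices of $K$ whose $g_X$-value is in a random residue class modulo $a^{t+1}$. Each resulting component $K'$ has at most $ra^{t+1}$ vertices of $X$. Put these on a path of the forest, and recurse below them on the components of $K'-X$.

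Consider the rounds that involve a vertex $v$ of a part $X_v$. They use distinct parts $X$. In such a round, take a shortest path from $X_v$ to $X$ among the parts meeting $K$. By the clique property, no inner vertex is later than both its neighbors on this path. Since $X$ is earliest, the path is decreasing.

All parts reachable from $X_v$ by surviving decreasing paths lie on a single such path, obtained by always moving to the latest surviving earlier neighbor. Hence $v$ takes part in at most $a^t$ rounds. It is deleted with total probability at most $(t+1)/a$, and the forest has at most $ra^{2t+1}$ levels. ∎

## 3. Separators that are level sets

In this section $F$ is a connected $K_r$-minor-free graph and $w$ is a probability measure on its vertices.

Given positive vertex lengths $y$ and a nonempty vertex set $A$, let $g(v)$ be the least total length of a path from $A$ to $v$, not counting $v$. We call $I_v=[g(v),g(v)+y(v)]$ the *intervals grown from $A$*. Adjacent vertices have intersecting intervals. So if no interval of a connected set contains $\tau$, then its intervals all lie below $\tau$ or all lie above $\tau$.

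The next proof adapts that of Alon, Seymour and Thomas [AST]. A bound of the same form also follows from [MPW].

**Lemma 5.** For vertex costs $s\ge0$, there is a set $S$ with $s(S)\le r^2\|s\|_2$ such that every component of $F-S$ has weight at most $1/2$.

*Proof.* By continuity assume $s>0$, and put $R=\|s\|_2$. A *configuration* consists of a connected set $C$ with $w(C)>1/2$ and disjoint, connected, pairwise adjacent sets $B_1,\dots,B_m$ outside $C$, such that
$$N(C)\subseteq\textstyle\bigcup_i B_i\quad\text{and}\quad s(N(C)\cap B_i)\le rR\ \text{ for all } i.$$
Here $N(C)$ is the set of neighbors outside $C$. The set $C=V(F)$ with $m=0$ is a configuration. Take one with $C$ minimal and discard the $B_i$ not adjacent to $C$. Then $m\le r-2$. Let $A_i=C\cap N(B_i)$, and grow intervals from each $A_i$ in $F[C]$ with lengths $s$.

It suffices to find $X\subseteq C$ with $s(X)\le rR$ such that $F[C]-X$ has no component of weight above $1/2$. Then $S=N(C)\cup X$ works.

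Suppose first that some $x\in C$ has all its $m$ intervals inside $[0,R]$. Then there is a connected set $X\ni x$ in $C$, of cost at most $rR$, that meets every $A_i$. A component of $F[C]-X$ of weight above $1/2$ would give a smaller configuration with $B_{m+1}=X$. So $X$ is as required.

Otherwise, for $\tau\in(0,R)$ let $X$ consist of the vertices having $\tau$ in one of their intervals. Its average cost is at most $m\|s\|_2^2/R\le rR$, and we fix $\tau$ attaining this bound. A component of $F[C]-X$ that meets $A_i$ has all its $i$-th intervals below $\tau$. So no component meets every $A_i$.

Suppose a component $C'$ has weight above $1/2$, and say it misses $A_i$. Replace $B_i$ by the component $B_i'$ of $F[B_i\cup(C\setminus C')]$ that contains it. Replace $C$ by the component $C''$ of $F[C\setminus B_i']$ that contains $C'$. Every edge from $B_i'$ to $C''$ ends in $C'$, and therefore starts in $X$. So this is a configuration. It is smaller because $A_i\subseteq B_i'$, a contradiction. ∎

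We next use metrics of small $\ell_2$-norm that spread out the vertices, an idea from [BLR, KLPT].

**Lemma 6.** One can compute closed intervals $(I_v)_{v\in V(F)}$ with $\sum_v|I_v|^2=O(1)$ such that:

- adjacent vertices have intersecting intervals;
- for every $\tau\in(0,1)$, each component of $F-\{v:\tau\in I_v\}$ has weight at most $\eta:=1/12$.

*Proof.* Call $S$ *good* if all components of $F-S$ have weight at most $1/32$. A constant number of applications of Lemma 5 gives, for any costs $s$, a good set of cost $O(\|s\|_2)$.

Let $y$ be the point of least norm in the convex hull of the indicator vectors of good sets. Every good $S$ satisfies $\|y\|_2^2\le y(S)$. Taking $s=y$ gives $\|y\|_2=O(1)$.

Let $d_y(u,v)$ be the least $y$-length of a $u$–$v$ path, counting both ends. Since $y$ is the vector of marginals of a random good set, the union bound gives
$$\sum_v w(v)\min\{1,d_y(u,v)\}\ge1-\eta/2\qquad\text{for every }u.\tag{1}$$
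Minimizing $\|y\|_2^2$ subject to (1) and $y\ge0$ is a convex quadratic program of polynomial size, with variables for the truncated distances. So such a $y$ can be computed. Add $1/|V(F)|$ to each coordinate to make $y$ positive. By (1),
$$w(\{v:d_y(u,v)\le1/2\})\le\eta\qquad\text{for every }u.\tag{2}$$

Give each edge $uv$ length $y(u)+y(v)$, and put $\tau_0=\eta/(16\beta)$. Using (T1) with $\Delta=1/2$, find a partition in which the vertices whose ball of radius $4\tau_0$ is split have total weight at most $\eta$. Let $A$ contain all vertices with $y>1/2$ and, from each cut edge, an end with the larger $y$-value. By (2), $A$ is nonempty.

Grow intervals from $A$ with lengths $y$. Fix $\tau\in(0,\tau_0)$ and a component $K$ of $F-\{v:\tau\in I_v\}$.

If $K$ lies above $\tau$, it avoids $A$. It is then contained in one set of the partition and has $y\le1/2$ throughout. So $w(K)\le\eta$ by (2).

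If $K$ lies below $\tau$, each $v\in K$ is joined to some $a\in A$ by a path of $y$-length less than $\tau_0$. As $y(a)<1/2$, there is a cut edge $aa'$ with $y(a')\le y(a)$. Both $a$ and $a'$ are within distance $4\tau_0$ of $v$. Thus the ball of $v$ is split, and again $w(K)\le\eta$.

Rescaling the line by $1/\tau_0$ finishes the proof. ∎

## 4. A hierarchy and its cuts

Fix $M=2^j$ with $j\ge1$. Put $q=c+2$ and $b=qj$.

A *hierarchy* of a connected unweighted graph is a sequence of nested partitions into connected *clusters*, with the singletons at level $0$ and the whole vertex set at level $b$. Clusters at different levels count as distinct, so the clusters form a rooted tree. A cluster $K$ of level $i\ge 0$ has *scale* $\rho(K)=2^i$. We give each level-$0$ cluster one child, a copy of itself with level $-1$ and scale $0$.

Let $\partial K$ be the set of edges with exactly one end in $K$. For an edge $f$, put $\lambda(f)=\max\{\rho(K):f\in\partial K\}$. For edge weights $\mu\ge0$, define
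$$s_0(K)=\max\{\rho(K')\,\mu(\partial K'):K'\text{ is }K\text{ or a descendant of }K\}.$$

**Lemma 7.** Let $Q$ be a $K_r$-minor-free graph with unit lengths and edge weights $\mu$ of total $W$. One can partition $Q$ into connected *blocks*, cutting weight $O(W/M^q)$, and find a hierarchy of each block with the following properties. Boundaries are taken within the block.

- **(H1)** Any two children of a cluster are joined by a sequence of at most $h$ of its children, consecutive ones being adjacent.
- **(H2)** Any two vertices of a cluster $A$ are joined in $A$ by an efficiently computable path with $O(\rho(A))$ edges and total $\lambda$-value $O(M\rho(A))$.
- **(H3)** The sum of $s_0(K)$ over all clusters of all blocks is $O(bW)$.

*Proof.* We use phases $p=0,\dots,q-1$. Let $Q_p$ be obtained from $Q$ by contracting the level-$pj$ clusters. It has unit lengths, and the weights of parallel edges are added.

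Apply (T2) with $R=M$ to the components of $Q_p$ to get level $(p+1)j$. Then, for $i=j-1,\dots,1$, split each level-$(pj+i+1)$ cluster by applying (T2) with $R=2^i$ to the subgraph of $Q_p$ it induces. In every application, choose an outcome that cuts at most a $2\beta/R$ fraction of the weight of the graph being split. The last split, into single vertices of $Q_p$, meets this bound with $R=1$ and has hop bound $3$. This gives (H1).

For (H2), let $A$ have level $pj+i$ with $1\le i\le j$. Take a shortest path in $Q_p[A]$, choose an edge of $Q$ for each of its edges, and fill in the gaps recursively inside the level-$pj$ clusters. For $p'\le p$, the path visits at most
$$(2^i+1)(M+1)^{p-p'}\le2^q\rho(A)/M^{p'}$$
clusters of level $p'j$. This also bounds the number of edges chosen in $Q_{p'}$, and each of those has $\lambda\le M^{p'+1}$. Summing over $p'$ proves (H2).

For (H3), let $\mu_p(K)$ be the weight of the edges inside $K$ that join different level-$pj$ clusters. By construction $\mu_p(V(Q))\le(2\beta/M)^pW$ for $p\le q$. The case $p=q$ bounds the weight between blocks. Put
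$$\operatorname{vol}(K)=\sum_{p<q}M^p\mu_p(K).$$
This is monotone under inclusion, and it sums to $O(W)$ over each level.

Let $x(A)$ be the weight of the edges between different children of $A$. By construction $\rho(A)x(A)\le4\beta\operatorname{vol}(A)$. If $K'$ is a descendant of $K$, each edge of $\partial K'$ either lies in $\partial K$ or is counted in $x(A)$ for a proper ancestor $A$ of $K'$ no higher than $K$. Summing a geometric series gives
$$s_0(K)\le\rho(K)\mu(\partial K)+4\beta\operatorname{vol}(K).$$
Also $\sum_K\rho(K)\mu(\partial K)\le\sum_A2\rho(A)x(A)$. Therefore $\sum_Ks_0(K)\le12\beta\sum_K\operatorname{vol}(K)=O(bW)$. ∎

Until the end of Section 5, $Q$ denotes one block and $V$ its vertex set.

An *opening* is a set $\mathcal O$ of clusters of nonnegative level that contains the root and is closed under taking parents. Its members are *open*, and all other clusters are *closed*. The *frontier* $\mathcal F$ consists of the closed clusters with an open parent. It is a partition of $V$.

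**Lemma 8.** There is a constant $C\ge1$ with the following property. Given an opening $\mathcal O$, costs $s\ge0$ on $\mathcal F$ and a probability measure $w$ on $\mathcal F$, one can find $\mathcal S\subseteq\mathcal F$ and $N\subseteq V$ such that:

1. every component of $Q-\bigcup\mathcal S$ has weight at most $1/12$;
2. $s(\mathcal S)\le C\|s\|_2$ and $|N|\le C\sqrt{|\mathcal O|}$;
3. the parent of every member of $\mathcal S$ meets $N$.

*Proof.* Apply Lemma 6 to the quotient $Q/\mathcal F$. Choose $\tau\in(0,1)$ uniformly and let $\mathcal S=\{K\in\mathcal F:\tau\in I_K\}$. Property 1 holds, and $\mathbb E\,s(\mathcal S)=O(\|s\|_2)$ by Cauchy–Schwarz.

For an open cluster $A$, let $I_A$ be the union of the intervals of its frontier descendants. It is an interval because $A$ is connected. Call $A$ *critical* if $\tau\in I_A$ but $\tau\notin I_{A'}$ for every open child $A'$. Let $N$ contain one vertex from each critical cluster. Every open $A$ with $\tau\in I_A$ contains a critical cluster, so property 3 holds.

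Take children of $A$ whose intervals contain the two endpoints of $I_A$, and join them by (H1). The intervals of these at most $h$ children cover $I_A$. If $A$ is critical, then $\tau$ lies in the interval of one of these children that is on the frontier. Hence
$$\Pr[A\text{ is critical}]\le h\,m_A,$$
where $m_A$ is the largest length $|I_K|$ of a frontier child $K$ of $A$, or $0$ if there is none. Different clusters have different children, so $\sum_Am_A^2=O(1)$. Cauchy–Schwarz gives $\mathbb E|N|=O(\sqrt{|\mathcal O|})$. Markov's inequality now gives property 2. ∎

## 5. Routing trees

A *routing tree* for $Q$ consists of:

- a rooted tree $T$ with a *bag* $B_t\subseteq V$ at each node $t$;
- for each $v\in V$, a *home* node $t(v)$ with $v\in B_{t(v)}$;
- for each edge $e=uv$, a *route*. This is a sequence of pairs $(t_i,z_i)$ with $z_i\in B_{t_i}$, from $(t(u),u)$ to $(t(v),v)$, in which consecutive nodes are equal or adjacent.

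The *excess* of $e$ is $\xi(e)=\sum_i d_Q(z_i,z_{i+1})-1\ge0$. Put $S_0=\sum_Ks_0(K)$.

**Proposition 9.** Suppose $Q$ is a subgraph of a graph with a given elimination forest of at most $P$ levels. One can compute a routing tree with at most $P$ levels, bags of size $O(bM)$, and
$$\sum_e\mu(e)\xi(e)=O\!\left(\frac{S_0}{bM}\right).$$

Throughout the proof, $k=C'bM$ for a sufficiently large integer constant $C'$.

### 5.1 The recursion

Each node of $T$ receives a *state* consisting of:

- a nonempty connected set $U\subseteq V$;
- a set $Z\subseteq V$ of at most $6Ck$ *portals*;
- an opening $\mathcal O$ with $|\mathcal O|\le2k^2$, such that $U$ is a union of frontier clusters;
- for each edge $e=uv$ with $u\in U$ and $v\notin U$, a *wire* $\omega$. This is a walk in $Q$ from $u$ to a portal, and it has weight $\mu(\omega)=\mu(e)$.

Wires may leave $U$. At the root, $U=V$, $Z=\emptyset$, and only the root cluster is open.

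The *size* of a cluster in a state is
$$s(K)=s_0(K)\,\mathbf 1[K\subseteq U]+\sum_{\omega}\mu(\omega)\sum_{\substack{f\in\omega\\ f\cap K\ne\emptyset}}\min\{\rho(K),\lambda(f)\},\tag{3}$$
where the edges of a wire are counted with multiplicity. Level-$(-1)$ clusters have size $0$. A closed cluster is contained in $U$ or disjoint from it. Therefore no child of a closed cluster is larger than its parent.

A node $t$ is processed in three steps.

**Step 1: open.** Let $x$ be the top vertex of $U$. Open all clusters of nonnegative level that meet $Z\cup\{x\}$. Then open a largest frontier cluster $k^2$ times, stopping early if all frontier sizes are zero. Now
$$|\mathcal O|\le3k^2+(b+1)(6Ck+1)\le4k^2.$$
From here on, $\mathcal O$ and $\mathcal F$ refer to this enlarged opening. Put
$$\theta=\max_{K\in\mathcal F}s(K),\qquad \sigma=\sigma_t=\Big(\sum_{K\in\mathcal F}s(K)^2\Big)^{1/2}.$$

**Step 2: cut.** Assign each open cluster to one of its frontier descendants. Consider three measures on $\mathcal F$, giving $K$ the mass $s(K)^2$, the mass $|K\cap Z|$, and the number of open clusters assigned to $K$. Normalize each, replacing a zero measure by any probability measure, and let $w$ be their average.

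Apply Lemma 8 to the whole block, with costs $s$ and measure $w$. Add the level-$(-1)$ cluster $\{x\}$ to $\mathcal S$ and add $x$ to $N$. Then $s(\mathcal S)\le C\sigma$ and $|N|\le3Ck$. Each component of $Q-\bigcup\mathcal S$ carries at most a quarter of each of the three measures. Set $B_t=Z\cup N$ and $t(x)=t$.

The *parts* are the members of $\mathcal S$ and the components of $Q-\bigcup\mathcal S$. Every edge $f$ between two parts has an end in a member of $\mathcal S$. Fix such an end, the *gate* of $f$, choosing $x$ if $x$ is an end. Let $K_f\in\mathcal S$ contain the gate, so that $f\in\partial K_f$.

Using (H2) in the parent of $K_f$, fix a path from the gate to $N$, called the *tail* of $f$. It has $O(\rho(K_f))$ edges and total $\lambda$-value $O(M\rho(K_f))$. If $K_f$ has level $-1$, the tail has no edges.

**Step 3: recurse.** For each part $R\ne\{x\}$ and each component $U'$ of $Q[U\cap R]$, create a child with vertex set $U'$ and
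$$Z'=(Z\cap R)\cup N,\qquad\mathcal O'=\{A\in\mathcal O:A\text{ meets }R\cup N\}.$$

To define its wires, consider an edge $uv$ with $u\in U'$ and $v\notin U'$. If $v\notin U$, start with the existing wire, which we call *old*. If $v\in U$, start a *new* wire with the one-edge walk $uv$, which leaves $R$. If the walk stays in $R$, keep it. Otherwise let $f$ be its first edge leaving $R$. Truncate the walk at the gate of $f$, which is just before or just after $f$, and append the tail of $f$.

**The child states are valid.** An open cluster that meets $\bigcup\mathcal S$ contains the parent of a member of $\mathcal S$, and so it meets $N$. This has two consequences. The first is:

> $(\ast)$ A cluster meeting $R\cup\bigcup\mathcal S$ is open in the child exactly when it is in $\mathcal O$. It is on the child's frontier exactly when it is in $\mathcal F$.

Since frontier clusters are connected, $U'$ is therefore a union of frontier clusters of the child.

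Second, a member of $\mathcal O'$ that avoids $N$ is contained in $R$, and $R$ is then a component of $Q-\bigcup\mathcal S$. Hence
$$|\mathcal O'|\le|\mathcal O|/4+(b+1)|N|\le2k^2.$$

If $R$ is a component, then $|Z\cap R|\le|Z|/4$. If $R\in\mathcal S$, then $|Z\cap R|\le1$ by Step 1. In both cases $|Z'|\le6Ck$. Every wire of the child ends in $Z'$.

Each vertex is the top vertex at exactly one node, so $T$ has $|V|$ nodes and the construction takes expected polynomial time. The top vertices along a branch of $T$ form a strictly descending chain in the elimination forest. So $T$ has at most $P$ levels. Bags have size at most $9Ck$.

### 5.2 Routes

Let $e=uv$, and let $t$ be the last node whose set $U$ contains both ends. There $e$ joins two parts. Let $z\in N$ be the end of its tail. We construct a half-route from $(t,z)$ to $(t(u),u)$, do the same for $v$, and join the two halves.

If $u=x$, then $z=u$ and there is nothing to do. Otherwise descend through the nodes whose sets contain $u$, following the endpoint of the wire of $e$ from $u$. Enter each node at the current endpoint, which lies in that node's set $Z$. Then move within the bag to the updated endpoint. At $t(u)$, move to $u$ instead.

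The endpoint moves only by appending edges to the wire or deleting edges from its end. Each edge is appended once and deleted once. Apart from tails, the two wires of $e$ start with a single edge between them. Hence $\xi(e)$ is at most twice the total length of all tails ever appended to these wires.

At a node $t$, define
$$\gamma_t=\sum\mu(\omega)\rho(K_f),$$
summed over the wires $\omega$ that receive a tail at $t$, where $f$ is the edge whose tail is used. We have shown that $\sum_e\mu(e)\xi(e)=O(\sum_t\gamma_t)$.

An old wire in this sum contains $f\in\partial K_f$, so it contributes at least $\mu(\omega)\rho(K_f)$ to $s(K_f)$. A new wire with $K_f=K$ has $K\subseteq U$ and comes from an edge of $\partial K$. Each edge creates at most two new wires, so these contribute at most $2s_0(K)$ to $\gamma_t$. Thus
$$\gamma_t\le2s(\mathcal S)\le2C\sigma_t.\tag{4}$$
It remains to prove that $\sum_t\sigma_t=O(S_0/k)$.

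### 5.3 The potential

Call a function $g$ on clusters *admissible* for a state if it vanishes off the frontier, takes values in $[0,1]$, and has $\|g\|_2\le k$. Define
$$\Psi=\min_{g\text{ admissible}}\ \sum_{K\text{ closed}}(2-g(K))\,s(K)\ \ge0.$$
Let $\Psi_t$ be the potential on entering $t$, and let $\Psi^*$ be the potential after Step 1. At the root, $\Psi_t\le2S_0$.

Opening a frontier cluster $K$ lowers the potential by at least $s(K)$, as one sees by dropping the coordinate $K$ from an optimal $g$. The largest frontier size never increases during Step 1. Hence
$$\Psi^*\le\Psi_t-k^2\theta.\tag{5}$$
This also holds if Step 1 stops early, because then $\theta=0$.

For a child $U'$ in a part $R$, let $s^-_{U'}$ be the *inherited* portion of its sizes (3). It consists of the $s_0$-term and the contributions of the retained portions of old wires. Then $\sum_{U'}s^-_{U'}\le s$ pointwise. Moreover, $s^-_{U'}$ is supported on clusters meeting $R\cup\bigcup\mathcal S$, to which $(\ast)$ applies. Let $\Psi^-_{U'}$ be the child's potential computed with these sizes.

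**Claim.** $\sum_{U'}\Psi^-_{U'}\le\Psi_t-k\sigma/2$.

*Proof.* Suppose $\sigma\le2k\theta$. In each child use an optimal $g$ for $\Psi^*$, restricted to the clusters meeting $R\cup\bigcup\mathcal S$. It is admissible by $(\ast)$. So the sum is at most $\Psi^*$, and (5) proves the claim.

Suppose $\sigma>2k\theta$. For a child whose part is a component $R$, put $g(K)=2ks(K)/\sigma$ on the frontier clusters inside $R$, and $g=0$ elsewhere. This is admissible because $R$ carries at most a quarter of $\sigma^2$. For the other children put $g=0$.

A cluster of $\mathcal F\setminus\mathcal S$ has positive inherited size only in children from its own component. Therefore
$$\sum_{U'}\Psi^-_{U'}\le2\sum_{K\text{ closed}}s(K)-\frac{2k}{\sigma}\sum_{K\in\mathcal F\setminus\mathcal S}s(K)^2.$$
We have $\sum_{K\in\mathcal S}s(K)^2\le\theta C\sigma\le\sigma^2/4$, so the subtracted term is at least $3k\sigma/2$. By Cauchy–Schwarz, $\Psi^*\ge2\sum_{K\text{ closed}}s(K)-k\sigma$. The sum is thus at most $\Psi^*-k\sigma/2$. ∎

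Two kinds of edges contribute to the children's sizes without being inherited.

*Tails appended at $t$.* An edge $f$ meets at most $2(b+1)$ clusters of positive scale. Per unit weight, it adds at most $\lambda(f)$ to the size of each. So the tails raise the children's potentials by $O(bM)\gamma_t$ in total. By (4), this is at most $k\sigma_t/4$ when $C'$ is large enough.

*The initial edge $e=uv$ of a new wire.* Let $J_t$ be twice the total size these edges add to closed clusters of the children. This bounds their effect on the potentials. In the child containing $u$, a closed cluster containing $u$ lies inside $U'$ and so avoids $v$. Thus every closed cluster $K$ meeting $e$ has $e\in\partial K$. Over the entire recursion each edge creates at most two new wires, so
$$\sum_tJ_t\le4\sum_K\rho(K)\mu(\partial K)\le4S_0.$$

Together with the claim, these bounds give
$$\sum_{t'\text{ child of }t}\Psi_{t'}\le\Psi_t-k\sigma_t/4+J_t.$$
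Summing over all nodes yields $\sum_tk\sigma_t/4\le6S_0$. This proves Proposition 9. ∎

## 6. Proof of Theorem 1

Write $\phi(v)=d_G(o,v)$, and put
$$\delta=M^{-(c+1)},\qquad\alpha(u,v)=\frac{d_G(u,v)}M+\frac{\phi(u)+\phi(v)}{M^c}.$$
We construct a random embedding of treewidth $O(M\log M)$ in which each pair has expected error $O(\alpha(u,v))$. Taking $M=\Theta(1/\varepsilon)$ with a large enough constant then proves the theorem.

We first fix weights $\nu\ge0$ on the pairs of distinct vertices, and construct $H$ with
$$\mathbb E\sum_{u,v}\nu(u,v)\big(d_H(u,v)-d_G(u,v)\big)=O\Big(\sum_{u,v}\nu(u,v)\alpha(u,v)\Big).\tag{6}$$

### Cells

Subdivide the edges not incident with $o$ so that each resulting edge $xy$ has length $\ell(xy)\le\delta\min\{\phi(x),\phi(y)\}$. Geometrically spaced points achieve this with polynomially many new vertices, and the graph stays $K_r$-minor-free. On $G-o$, define the *relative length*
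$$\ell'(xy)=\frac{\ell(xy)}{\min\{\phi(x),\phi(y)\}}\le\delta.$$
Along an edge, $\phi$ grows by a factor of at most $1+\ell'$. Therefore
$$\text{a walk from }x\text{ of relative length }\Lambda\text{ has true length at most }\Lambda e^{\Lambda}\phi(x).\tag{7}$$

Apply (T1) to each component of $G-o$, with relative lengths and $\Delta=\delta$. Split the resulting sets into connected components, called *cells*, and choose a *center* in each cell. Let $Q$ be the graph obtained by contracting the cells, with unit lengths. Centers of adjacent cells are at relative distance at most $3\delta$.

Fix an oriented shortest path for each pair $u,v$. The host will join $o$ to every original vertex, so a pair whose path contains $o$ has no error. We ignore such pairs.

A *crossing* of the pair $u,v$ is an edge $xy$ of its path that joins two different cells. Give it weight $\nu(u,v)\,\delta\,\phi(x)$. Let $\mu(e)$ be the total weight of the crossings that map to the edge $e$ of $Q$, and let $W=\sum_e\mu(e)$. An edge $xy$ joins different cells with probability at most $\beta\ell'(xy)/\delta$. Hence
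$$\mathbb E\,W\le2\beta\sum_{u,v}\nu(u,v)\,d_G(u,v).\tag{8}$$

Apply Lemma 4 to $Q$ with $a=M^q$, and delete all edges incident with $Y$. The remaining graph has an elimination forest with at most $M^p$ levels, where $p=2rq+r=O(1)$. Apply Lemma 7 to this graph and Proposition 9 to each block. The routing trees have bags of size $O(M\log M)$, and by (H3),
$$\sum_e\mu(e)\xi(e)=O(W/M),\tag{9}$$
where the sum is over the edges inside blocks.

Call an edge of $Q$ *bad* if it was deleted, joins two blocks, or has $\xi(e)>1/\delta$. Since $M^{-q}=\delta/M$, the bad edges have expected total weight $O(\delta W/M)$, conditional on the cells.

### The host graph

For each routing tree $T$, form a graph $T^+$ as follows. For $i=0,\dots,p-1$, join every non-root node to its nearest proper ancestor whose depth is divisible by $M^i$. The root has depth $0$.

Give each node the set consisting of itself and these ancestors. A child's set, minus the child, is contained in its parent's set. So these sets form a tree decomposition of $T^+$ of width at most $p$.

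Any interval of depths splits into at most $2pM$ intervals of the form $[mM^i,(m+1)M^i]$ with $i<p$. Hence any two nodes are joined in $T^+$ by a path of at most $4pM$ edges that is a subsequence of their path in $T$.

The host $H$ has the original vertices of $G$. It also has a vertex $(t,z)$ for each node $t$ and each cell $z\in B_t$, which represents the center of $z$. Its edges join:

- $o$ to every other original vertex;
- each original vertex $u\ne o$, lying in the cell $X_u$, to all vertices $(t(X_u),z)$;
- $(t,z)$ to $(t',z')$ whenever $tt'$ is an edge of $T^+$.

The length of an edge is the distance in $G$ between the points its ends represent. So $H$ is an embedding.

To bound its treewidth, replace each node $t$ in the decomposition of $T^+$ by all the vertices $(t,z)$. Attach a leaf bag for each original vertex, add $o$ to every bag, and link the decompositions of the blocks. The width is $O(M\log M)$.

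### The error

If a pair has a crossing $xy$ that maps to a bad edge, then
$$d_H(u,v)\le\phi(u)+\phi(v)\le d_G(u,v)+2\phi(x).$$
The total weighted error of such pairs is at most $2/\delta$ times the weight of the bad edges. This is $O(W/M)$ in expectation.

For any other pair, all cells on its path lie in one block. Start with $(t(X_u),X_u)$ and concatenate the routes of its crossings in order, reversing routes where necessary. The nodes in this sequence form a walk in $T$ from $t(X_u)$ to $t(X_v)$.

Take the short path in $T^+$ between these two nodes. For each of its nodes, *select* the first position of the sequence at that node. A walk in a tree first visits the nodes of the path between its ends in their order along that path. So the selected positions, of which there are at most $4pM+1$, occur in order. Together with $u$ and $v$ they form a path in $H$.

To bound its length, consider a crossing $xy$ that maps to $e$. There is a closed walk from $x$ that visits, in order, the centers of all cells on the route of $e$, and has relative length at most
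$$\delta+3\delta(1+\xi(e))+2\delta=\delta(6+3\xi(e))\le9.$$
By (7), this *excursion* has true length $O(\delta\phi(x)(1+\xi(e)))$. The initial position has a similar excursion from $u$, of length $O(\delta\phi(u))$.

Follow the shortest $u$–$v$ path, making only the excursions that contain a selected position. This walk visits the selected centers in order. By the triangle inequality, it is at least as long as the path in $H$. Every $x$ on the shortest path has $\phi(x)\le\phi(u)+\phi(v)$. Therefore
$$d_H(u,v)-d_G(u,v)\le O(M\delta)\big(\phi(u)+\phi(v)\big)+O(1)\sum_{\text{crossings }xy}\delta\,\phi(x)\,\xi(e_{xy}),$$
where $e_{xy}$ is the edge of $Q$ to which $xy$ maps. Multiply by $\nu(u,v)$ and sum. Since $M\delta=M^{-c}$, the bounds (8) and (9) give (6).

### From weighted averages to every pair

We use standard multiplicative weights. The *loss* of a pair in $H$ is $(d_H-d_G)/\alpha$. It lies in $[0,M^c]$, because $d_H(u,v)\le\phi(u)+\phi(v)$. For any weights $\pi$ on pairs, (6) with $\nu=\pi/\alpha$ lets us find a host whose $\pi$-average loss is at most a constant $C''$.

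Start with all weights equal to $1$. In each of $m=\lceil2M^c\log_2n\rceil$ rounds, find such a host and multiply the weight of each pair by $1+\mathrm{loss}/M^c$. The final total weight is at most $n^2e^{C''m/M^c}$. A pair with total loss $\Lambda$ has final weight at least $2^{\Lambda/M^c}$. Hence $\Lambda/m\le1+C''/\ln2$ for every pair.

A uniformly random one of the $m$ hosts has expected error $O(\alpha(u,v))$ for every pair. This proves Theorem 1. ∎

**Proof of Corollary 3.** Let $o$ be the depot and $\kappa$ the capacity. Apply Theorem 1 with $c=1$ and accuracy $\varepsilon/(\kappa+1)$. A tour of length $\Lambda$ serves at most $\kappa$ clients, each within distance $\Lambda/2$ of $o$. Its expected length in $H$ is therefore at most $(1+\varepsilon)\Lambda$. Conversely, every solution in $H$ gives a solution in $G$ of no greater cost.

By [CFKL, Theorem 8], an instance with $n'$ vertices and treewidth $w$ can be $(1+\varepsilon)$-approximated in time $(\kappa\varepsilon^{-1}\log n')^{O(\kappa w/\varepsilon)}n'^{O(1)}$. Substitute $w=O(\varepsilon^{-1}\log(1/\varepsilon))$, use $(\log n')^d\le d^{O(d)}n'$, and rescale $\varepsilon$. ∎

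## 7. Proof of Theorem 2

We sum contributions from many scales of a grid, in the spirit of the multiplicative lower bounds of [AKPW, CG].

Let $k$ be a power of two, $L=2^{12}k$ and $N=L^2$. Let $G$ be the $N\times N$ grid with unit edges, plus one vertex joined to all grid points by edges of length $2L$. This graph is $K_6$-minor-free. Grid points are at distance $\min\{\|u-v\|_1,4L\}$, and $D=4L$.

A *demand* is an unordered pair of grid points in a common row or column, at distance between $1$ and $L$. There are at most $2N^2L$ demands. Let $H$ be any embedding of treewidth less than $k$. The *error* of a demand is $d_H-d_G$.

**Claim.** For each $t\in\{1,2,4,\dots,L/2\}$, at least a $1/(64t)$ fraction of the demands have error greater than $t$.

*Proof.* Put $s=tL$. Root a tree decomposition of $H$ whose bags have size at most $k$. Repeatedly choose a deepest bag whose subtree contains more than $s^2/2$ grid points not yet discarded, and discard those points. The union $Y$ of the chosen bags has $|Y|\le2kN^2/s^2$. Each component of $H-Y$ contains at most $s^2/2$ grid points.

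Group the grid points by component, making each grid point of $Y$ its own group. Call a pair *separated* if its points are in different groups.

**Many demands are separated.** Tile the grid by $s\times s$ squares. Two independent uniform points of a square are separated with probability at least $1/2$. For each of the $2s$ rows and columns of the square, consider the probability that two independent uniform points of that line are separated. Joining two points of the square by one horizontal and one vertical step shows that these probabilities sum to at least $s/2$.

Cut a line into segments of $L/2$ points. Join two uniform points of the line through an independent uniform point in each segment strictly between theirs. Every step between distinct points is a demand. Conditional on the two end segments, a given demand occurs as a step with probability at most $2/(L/2)^2$. So a line containing $m$ separated demands has separation probability at most $8m/L^2$.

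Each square therefore contains at least $sL^2/16$ separated demands. The whole grid contains at least $N^2L/(16t)$.

**Few separated demands have small error.** A shortest path in $H$ for a separated demand passes through some $y\in Y$. Fix $y$. Let $uv$ and $u'v'$ be horizontal demands, each written from left to right, that have error at most $t$ and shortest paths through $y$. Exchanging the paths at $y$ gives
$$d_G(u,v')+d_G(u',v)\le d_G(u,v)+d_G(u',v')+2t\le3L.$$
Both distances on the left are therefore $\ell_1$-distances. If the two rows are at distance $a$, the left side is at least $d_G(u,v)+d_G(u',v')+2a$. Hence $a\le t$.

Given $uv$, there are thus at most $3t$ choices for the row of $u'$, at most $8L$ for its column, and at most $L$ for $v'$. The same count applies to vertical demands. So at most $48tL^2$ demands with error at most $t$ have a shortest path through $y$. Over all of $Y$, this is at most
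$$48tL^2\cdot\frac{2kN^2}{t^2L^2}=\frac{96kN^2}{t}\le\frac{N^2L}{32t}.$$
At least $N^2L/(32t)$ demands therefore have error greater than $t$. ∎

Every $x\ge0$ is at least the sum of $t/2$ over the powers of two with $1\le t<x$. The claim covers $\log_2L$ values of $t$, so the average error of a demand is at least
$$\frac{\log_2L}{128}=\frac{\log_2L}{512L}\,D.$$
This holds for every embedding of treewidth less than $k$. In any distribution over such embeddings, some demand therefore has at least this expected error.

For small $\varepsilon$, let $L$ be the largest power of two with $\log_2L/(512L)>\varepsilon$. Then additive distortion $\varepsilon D$ requires treewidth at least $k=L/2^{12}=\Omega(\varepsilon^{-1}\log(1/\varepsilon))$. ∎
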